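\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathcal V}
\newcommand{\Col}{\mathcal C}
\newcommand{\N}{\mathcal N}
\newcommand{\X}{\mathcal X}
\newcommand{\Pl}{\mathcal P}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\title[Convergence of the lattice Boltzmann method]{Convergence of the Lattice Boltzmann Method to Leray Solutions of the Navier--Stokes Equations}
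\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{65M12, 76M28, 35Q30}
\keywords{Lattice Boltzmann method, Leray solutions, low Mach number limit, entropy stability, relative entropy, error estimates}

\begin{document}

\begin{abstract}
We prove that the fully discrete entropic lattice Boltzmann method on the lattices D2Q9, D3Q19 and D3Q27, with bounce-back walls, converges along subsequences to Leray solutions of the incompressible Navier--Stokes equations. The result is global in time. It holds for all data of finite energy, all bounded $C^1$ domains and all relaxation parameters $0<\omega<2$, and no bound on the numerical solution is assumed. In two dimensions we also obtain strong convergence of the classical scheme with polynomial equilibrium, which has no entropy inequality, for all data of finite energy. For smooth periodic flows we derive an error estimate of second order in the Mach number that is uniform in the viscosity and includes the Euler equations.
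\end{abstract}

\maketitle

\section{Introduction}

The lattice Boltzmann method \cite{QHL} is one of the most widely used solvers for incompressible flow. It evolves a weakly compressible gas with finitely many velocities, so the mesh size and the Mach number have to vanish together. Its convergence theory is limited. An early theorem for scalar convection--diffusion equations is due to Elton, Levermore and Rodrigue \cite{ELR}. Consistency with the Navier--Stokes system is analysed in \cite{JKL,SK}. Models with discrete velocities but continuous space and time are treated, locally in time, in \cite{JYo,Gu}. An entropy inequality for an under-relaxed vectorial scheme was recently obtained in \cite{ABNT}.

The closest result is that of Junk and Yang \cite{JYa}, who prove convergence of fully discrete schemes in periodic and bounded domains. Their argument perturbs an asymptotic expansion around a smooth Navier--Stokes solution at fixed viscosity. To our knowledge, it has remained open whether the method converges when no smooth solution is available. We also know of no error estimate that survives the limit $\omega\to2$, in which flows at high Reynolds number are computed. We settle both questions for the entropic scheme.

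Our starting point is the analysis by Anandan, Arun, Krishnamurthy and Luk\'a\v{c}ov\'a-Medvi\v{d}ov\'a \cite{AAKL} of a finite volume method for the barotropic Euler equations. There, the dissipation in a discrete energy inequality bounds the consistency errors uniformly in the Mach number, solenoidal test functions remove the stiff pressure, and the relative energy measures the distance to the incompressible flow. We follow this plan. The analysis in \cite{AAKL} assumes bounded numerical solutions and a smooth limit, and most of our work goes into doing without these two assumptions.

\subsection{Background}

\subsubsection{Entropic schemes}
The usual polynomial equilibria admit no $H$-theorem \cite{YL}. The entropic method of Karlin, Ferrante and \"Ottinger \cite{KFO}, see also \cite{BYCW,AKO}, restores it by relaxing towards the minimiser of a discrete Boltzmann entropy and by limiting the over-relaxation.

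\subsubsection{Hydrodynamic limits}
The derivation of Leray solutions from kinetic theory was formulated by Bardos, Golse and Levermore \cite{BGL}. It was achieved by Saint-Raymond \cite{SR} for the BGK equation and by Golse and Saint-Raymond \cite{GSR} for the Boltzmann equation. Quastel and Yau \cite{QY} treat a stochastic lattice gas. From the kinetic theory we borrow the use of renormalised fluctuations, and we handle sound waves by the local argument of Lions and Masmoudi \cite{LM}. Comparison with a corrected local equilibrium in relative entropy goes back to Yau \cite{Yau}.

\subsubsection{Obstacles on a lattice}
The averaging and dispersion lemmas used in \cite{SR,GSR} need a continuum of velocities. On a lattice, compactness is in fact false, because the staggered momenta found by Zanetti \cite{Zan} are conserved. These grid-scale oscillations are not damped on the time scale of the collisions, and they exert a stress on the mean flow.

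\subsection{Main contributions}
\begin{itemize}
\item We identify the limit of the entropic scheme for all data of bounded entropy. It is a Navier--Stokes system coupled to $d$ staggered amplitudes (Theorem \ref{thm:limit}). The main tool is a dispersion estimate built from chains of free flights.
\item The amplitudes solve Fokker--Planck equations and cannot grow from zero, even at a singularity of the flow. This gives convergence to Leray solutions with no-slip walls in two and three dimensions (Theorem \ref{thm:leray}).
\item In two dimensions the classical polynomial scheme converges strongly for all data of finite energy (Theorem \ref{thm:poly}).
\item For smooth periodic flows the velocity error is $O(\e^2)$, where $\e$ is the Mach number, uniformly in the mesh size $h\le\e$ and in $\omega\in[1,2]$ (Theorem \ref{thm:error}).
\end{itemize}

\subsection{Outline}
Section \ref{sec:ns} fixes the notions of solution. Section \ref{sec:scheme} introduces the scheme and states its stability and consistency, which are proved in the appendices. Section \ref{sec:comp} contains the compactness lemmas. The main theorems are proved in Sections \ref{sec:conv} and \ref{sec:err}, and Section \ref{sec:conc} lists what remains open.

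\section{The Navier--Stokes System and its Weak Solutions}\label{sec:ns}

Let $d\in\{2,3\}$, $\T^d=(\R/\Z)^d$, and let $\Omega\subseteq\T^d$ be an open set with $C^1$ boundary. This includes the torus, periodic channels and, after scaling, every bounded $C^1$ domain. Functions on $\Omega$ are extended by zero. Unless indicated otherwise, $\int$ is taken over $\T^d$ and $\iint$ over $(0,\infty)\times\T^d$, and $\|\cdot\|$ is the norm of $L^2(\T^d)$. We consider
\begin{equation}\label{ns}
\partial_tu+\Div(u\otimes u)+\nabla p=\nu\Delta u,\qquad \Div u=0,\qquad u|_{\partial\Omega}=0 .
\end{equation}
Let $L^2_\sigma$ be the $L^2$-closure of the solenoidal fields in $C_c^\infty(\Omega)$, and let $\mathbb P$ be the orthogonal projection onto it.

\begin{definition}[Leray Solution]\label{def:leray}
A weak solution with datum $u_0\in L^2_\sigma$ is a solenoidal field $u\in L^\infty(0,\infty;L^2)\cap L^2_{loc}([0,\infty);H^1_0(\Omega))$ such that
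\[
\iint u\cdot\partial_t\psi+(u\otimes u-\nu\nabla u):\nabla\psi+\int u_0\cdot\psi(0)=0
\]
for all solenoidal $\psi\in C_c^\infty([0,\infty)\times\Omega)$. We take its representative that is weakly continuous in $L^2_\sigma$. It is a Leray solution if
\begin{equation}\label{energy}
\tfrac12\|u(t)\|^2+\nu\int_0^t\|\nabla u\|^2\le\tfrac12\|u_0\|^2\qquad\text{for all }t\ge0 .
\end{equation}
\end{definition}

\begin{theorem}[Two Dimensions; see {\cite[Chapter III]{Tem}}]\label{thm:2d}
For $d=2$ and $\nu>0$ the weak solution is unique and satisfies \eqref{energy} with equality.
\end{theorem}

For general data the scheme leads to a larger system, with scalar unknowns $s_1,\dots,s_d$:
\begin{subequations}\label{stag}
\begin{gather}
\partial_tu+\Div\Big(u\otimes u+\sum_js_j^2\,e_j\otimes e_j\Big)+\nabla p=\nu\Delta u,\qquad\Div u=0,\label{stag-u}\\
\partial_ts_j+\Div(s_jb_j-K_j\nabla s_j)=0,\qquad b_j=u+2u_je_j,\quad K_j=\nu\big(I+\tfrac72e_j\otimes e_j\big).\label{stag-s}
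\end{gather}
\end{subequations}
Repeated indices are not summed. Equation \eqref{stag-u} is understood as in Definition \ref{def:leray}. For \eqref{stag-s} we require $s_j\in L^\infty(0,\infty;L^2)\cap L^2_{loc}([0,\infty);H^1(\Omega))$ and the no-flux formulation
\begin{equation}\label{stag-weak}
\int_0^\infty\!\!\int_\Omega s_j\partial_t\psi+(s_jb_j-K_j\nabla s_j)\cdot\nabla\psi+\int_\Omega s_j^0\psi(0)=0,\qquad\psi\in C_c^\infty([0,\infty)\times\T^d).
\end{equation}

\section{Lattice Boltzmann Scheme}\label{sec:scheme}

\subsection{Mesh and Unknowns}
Let $h^{-1}$ be an even integer, let $\e>0$ be the Mach number, and put $\Delta t=\e h$ and $t^n=n\Delta t$. The fluid nodes are the points of $h\Z^d\cap\Omega$. We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of $h$ and $\e$.

For D2Q9 and D3Q27 the velocity set is $\V=\{-1,0,1\}^d$, with weights $w_c=(2/3)^d4^{-|c|^2}$. For D3Q19 one keeps the velocities with $|c|^2=0,1,2$, with weights $\frac13,\frac1{18},\frac1{36}$. For $y\in\R^\V$ let $\av y=\sum_cw_cy_c$ and $|y|^2=\av{y^2}$, and let $y^\perp$ be the component of $y$ orthogonal to the affine functions of $c$. We set $A=c\otimes c-\frac13I$. Odd moments vanish, and
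\begin{equation}\label{moments}
\av1=1,\qquad\av{c_jc_k}=\tfrac13\delta_{jk},\qquad\av{c_ic_jc_kc_l}=\tfrac19(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}).
\end{equation}

The populations are $w_cF_c$ with $F_c\ge0$, so that $F=1$ is the fluid at rest. Density, momentum and macroscopic velocity are
\[
\rho=\av F,\qquad J=\av{cF},\qquad U=\frac{J}{\e\rho}\quad(U=0\text{ if }\rho=0).
\]
The relative entropy and the entropy are
\[
H(F|R)=\av{F\log(F/R)-F+R}\ \ge|\sqrt F-\sqrt R|^2,\qquad H(F)=H(F|1).
\]
The equilibrium $M_F=M(\rho,J)$ minimises $H$ among the non-negative vectors with moments $(\rho,J)$. We put $D(F)=H(F)-H(M_F)$. If $F>0$, then $M_F>0$ and $\log M_F$ is affine in $c$, so $D(F)=H(F|M_F)$. Near $(\rho,J)=(1,0)$ the map $M$ is smooth, and \eqref{moments} gives
\begin{equation}\label{expand}
M_F=P_F+O(|J|^3),\qquad P_F=\rho+3c\cdot J+\tfrac92A:\frac{J\otimes J}\rho .
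\end{equation}

\subsection{Numerical Scheme}
One time step consists of a collision $F^*=\Col F$ at each fluid node, followed by streaming with bounce-back:
\begin{equation}\label{scheme}
\begin{aligned}
F_c(t^{n+1},x+hc)&=F^*_c(t^n,x)&&\text{if }x+hc\in\Omega,\\
F_{-c}(t^{n+1},x)&=F^*_c(t^n,x)&&\text{otherwise}.
\end{aligned}
\end{equation}
Streaming is a permutation of the pairs $(x,c)$ that preserves the weights. For $\omega\in(0,2]$ the entropic collision is
\begin{equation}\label{elbm}
\Col F=F+\tfrac\omega2\,\alpha(F)\,(M_F-F).
\end{equation}
Here $\alpha(F)$ is the largest $\alpha\ge1$ for which $F+\alpha(M_F-F)$ is non-negative and has entropy at most $H(F)$, and $\alpha(F)=2$ if $F=M_F$. If $\omega\le1$, all results below also hold with $\alpha\equiv2$. The classical collision of \cite{QHL}, used only in Section \ref{sec:poly}, is
\begin{equation}\label{lbgk}
\Col_{pol}F=F+\omega(P_F-F).
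\end{equation}
In both cases the viscosity is
\begin{equation}\label{visc}
\nu=\frac{\tau h}{3\e},\qquad\tau=\frac1\omega-\frac12 .
\end{equation}
We set $F=F^*=1$ at the nodes outside $\Omega$. Grid functions are extended as constants on the intervals $[t^n,t^{n+1})$ and on the cubes of side $h$ centred at the nodes.

\subsection{Entropy Stability}
The following properties are proved in Appendix \ref{app:stab}.

\begin{theorem}[Entropy Stability]\label{thm:stab}\leavevmode
\begin{enumerate}[(i)]
\item $\Col$ preserves $\rho$, $J$ and non-negativity, and it preserves positivity if $\omega<2$. Moreover, $H(F)-H(\Col F)\ge\min\{\frac\omega2,1-\frac\omega2\}D(F)$.
\item Near $F=1$ we have $\Col F=F+\omega(M_F-F)+\N(F)$ with $\av\N=0$ and $\av{c\N}=0$. In the coordinates $\mu=(\rho,J)$ and $f=F-M_F$,
\[
|\partial_\mu^k\partial_f^l\N|\le C|f|^{2-l}\qquad(k+l\le2,\ f\ne0).
\]
In particular, $\Col$ is of class $C^{1,1}$ there.
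\item For $R$ near $1$ and every $F\ge0$,
\[
H(\Col F|\Col R)\le(1+C|R-M_R|)\,H(F|R).
\]
\end{enumerate}
The neighbourhoods and constants in (ii) and (iii) do not depend on $\omega$.
\end{theorem}

\subsection{Consistency}
From here to the end of Section \ref{sec:conv} we use the diffusive scaling and assume
\begin{equation}\label{standing}
h=\e\to0,\qquad\omega\in(0,2)\text{ fixed},\qquad F^0>0,\qquad\int H(F^0)\lesssim\e^2 .
\end{equation}
Thus $\nu=\tau/3$. Streaming preserves the total entropy, so
\begin{equation}\label{balance}
\int H(F(t^n))+\e^{-2}\int_0^{t^n}\!\!\int\big(H(F)-H(F^*)\big)=\int H(F^0).
\end{equation}
Write $D=D(F)$. Theorem \ref{thm:stab}(i) and $H(F^*|M_F)\le D$ give
\begin{equation}\label{apriori}
\sup_t\int H(F)\lesssim\e^2,\qquad\iint D\lesssim\e^4,\qquad|\sqrt F-\sqrt{M_F}|+|\sqrt{F^*}-\sqrt F|\lesssim\sqrt D .
\end{equation}
We introduce the truncated fluctuation and its size,
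\[
\gamma_c=\e^{-1}\min\{F_c-1,1\},\qquad a=\e\max_c|\gamma_c|\in[0,1],
\]
together with
\begin{gather*}
g=\frac{F+F^*-2}{2\e},\qquad Q=\frac{F^*-F}{\e^2},\qquad q=\frac{2(\sqrt{F^*}-\sqrt F)}{\e^2},\\
r=\av g,\qquad m=\av{cg}=J/\e,\qquad\Pi=\e^{-1}\av{Ag}.
\end{gather*}
The average in $g$ is the usual trapezoidal variable \cite{HCD}. Fix a small $\eta_0>0$ such that \eqref{expand} and Theorem \ref{thm:stab}(ii) apply when $a\le\eta_0$. By the definition of $\tau$,
\begin{equation}\label{constit}
\e^2\big(\Pi+\tau\av{AQ}\big)=\big\langle A\big(F+\omega^{-1}(F^*-F)\big)\big\rangle=\e^2U\otimes U+
\begin{cases}O(a^3+D),&a\le\eta_0,\\O(1+|F|),&a>\eta_0.\end{cases}
\end{equation}

\begin{lemma}\label{lem:bounds}
Pointwise,
\begin{equation}\label{pointwise}
|\gamma^\perp|\lesssim\e^{-1}(\sqrt D+a^2),\qquad|U-\av{c\gamma}|\lesssim\e^{-1}a^2 .
\end{equation}
On bounded time intervals, $\gamma$ and $U$ are bounded in $L^\infty_tL^2_x$, $g$ in $L^\infty_tL^1_x$, $q$ in $L^2_tL^2_x$, and $Q$ and $\Pi$ in $L^2_tL^1_x$. Moreover, $m-U=O(\e)$ in $L^\infty_tL^1_x$, while $g-\gamma$ and $Q-q$ are $O(\e)$ in $L^2_tL^1_x$.
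\end{lemma}

\begin{proof}
If $a\le\eta_0$, then \eqref{pointwise} follows from \eqref{expand} and \eqref{apriori}. Otherwise it follows from $|\gamma|+|U|\lesssim\e^{-1}$. We always have $H(F)\gtrsim a^2$, and $H(F)\gtrsim1+|F|$ if $a>\eta_0$. Hence
\[
|m-U|+|\e^{-1}(F-1)-\gamma|\lesssim\e^{-1}H(F),\qquad|\Pi+\tau\av{AQ}|\lesssim\e^{-2}H(F).
\]
Finally, $g=\e^{-1}(F-1)+\frac\e2Q$ and $Q-q=\frac12q\,(\sqrt F+\sqrt{F^*}-2)$. All claims now follow from \eqref{apriori}.
\end{proof}

Let $\sigma_0=1$ and $\sigma_j(t^n,x)=(-1)^{n+x_j/h}$ for $1\le j\le d$, and let $\X=\e\partial_t+c\cdot\nabla$. The next theorem is proved in Appendix \ref{app:cons}.

\begin{theorem}[Consistency]\label{thm:cons}
Let $\varphi\in C_c^\infty(\R\times\T^d;\R^\V)$.
\begin{enumerate}[(a)]
\item Suppose that $j=0$ and $\varphi$ is even in $c$, or that $j\ge1$, $\varphi$ is odd in $c$ and $\varphi_c=0$ whenever $c_j=0$. Then
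\[
\iint\sigma_j\av{g\,\X\varphi+Q\varphi}+\int\sigma_j(0)\av{(F^0-1)\varphi(0)}=O(\e^2).
\]
\item Suppose that $j\ge1$, $\varphi$ is even in $c$ and $\varphi_c=0$ whenever $c_j\ne0$. Then $\iint\sigma_j\av{g\varphi}=O(\e^2)$.
\end{enumerate}
The parity conditions can be dropped if $\varphi$ is supported in $\R\times\Omega$. If $\varphi$ is supported in a fixed compact subset of $(0,\infty)\times\Omega$, both errors are $\lesssim\e^2\sum_{k=1}^3\|\X^k\varphi\|_{L^2_tL^\infty_x}$.
\end{theorem}

For $\psi\in C_c^\infty(\R\times\Omega;\R^d)$, take $j=0$ and $\varphi=c\cdot\psi$ in (a). This gives the momentum balance
\begin{equation}\label{mom}
\iint m\cdot\partial_t\psi+\Big(\frac r{3\e}I+\Pi\Big):\nabla\psi+\int m(0)\cdot\psi(0)=O(\e).
\end{equation}
For scalar $\psi\in C_c^\infty(\R\times\T^d)$, take $\varphi=c_j\psi$ in (a) and $\varphi=(1-c_j^2)\partial_j\psi$ in (b). Since $\av{(1-c_j^2)g}=\frac23r-\e\Pi_{jj}$, the second identity eliminates the stiff term $r/\e$ from the first, and
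\begin{equation}\label{smom}
\iint\sigma_j\Big(m_j\partial_t\psi+\sum_k(1+\tfrac12\delta_{jk})\Pi_{jk}\partial_k\psi\Big)+\int(\sigma_jm_j\psi)(0)=O(\e).
\end{equation}

\section{Compactness}\label{sec:comp}

We first exclude concentrations, and then show that the signs $\sigma_j$ are the only possible oscillations in space. Both facts rest on one property of the lattices. Let $\hat c=(1,c)$. For a node $z=(t,x)$ we write $z+k\hat c$ for $(t+k\Delta t,x+khc)$.

\begin{lemma}\label{lem:geom}
Let $\Pl\subset\R^d$ be an affine hyperplane. The group generated by $\{\hat c:c\in\V\setminus\Pl\}$ contains $\Lambda_j=\{(n,k)\in\Z^{1+d}:n+k_j\text{ even}\}$ for some $j$. In particular, $\V\setminus\Pl$ lies in no hyperplane.
\end{lemma}

\begin{proof}
Let $\Pl=\{\beta_0+\beta\cdot c=0\}$. After a change of sign and reflections of the coordinates, all coefficients are non-negative and some $\beta_j$ with $j\ge1$ is positive. Then $e_j$ and $e_j+e_k$, $k\ne j$, lie outside $\Pl$. So the group contains $(1,e_j)$ and $(0,e_k)$ for $k\ne j$. It also contains $(1,0)$ if $\beta_0>0$, and $(1,-e_j)$ if $\beta_0=0$.
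\end{proof}

\begin{lemma}[Dispersion]\label{lem:disp}
There is $\ell_0>0$ such that, for every integer $1\le L\le\ell_0/\e$,
\begin{equation}\label{disp}
a(t,x)\le C(\e L)^{-d/2}\sup_{t'\le t+1}\,\sup_B\|a(t')\|_{L^2(B)}+E_L(t,x),\qquad\iint E_L^2\le CL^2\e^4 .
\end{equation}
Here $B$ ranges over the balls of radius $C\e L$, and $C$ does not depend on $L$ or $\e$.
\end{lemma}

\begin{proof}
\textit{Step 1: two local inequalities.} Put $a_c=\e|\gamma_c|$, which is a Lipschitz function of $\sqrt{F_c}$. If streaming takes $(z,c)$ to $(z',c')$, then \eqref{apriori} gives
\begin{equation}\label{fly}
a_c(z)\le a_{c'}(z')+C\sqrt{D(z)} .
\end{equation}
Next, for every hyperplane $\Pl$,
\begin{equation}\label{turn}
a\lesssim\max_{c\notin\Pl}a_c+\sqrt D .
\end{equation}
To see this, call the right-hand side $\theta$. As $a\le1$, we may assume that $\theta$ is small. Then $|\log(M_F)_c|\lesssim\theta$ for $c\notin\Pl$. Since $\log M_F$ is affine, Lemma \ref{lem:geom} extends this bound to all $c$, and $|F-1|\lesssim\theta$ follows.

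\textit{Step 2: nodes far from the wall.} Call a fluid node deep if its distance from $\partial\Omega$ exceeds $(d+1)\sqrt d\,\e L$. Let $T_cy(z)=L^{-1}\sum_{k=0}^{L-1}y(z+k\hat c)$. Iterate \eqref{fly} along a flight, average over its length and use \eqref{turn}. As long as the flights avoid the wall, this gives
\[
a\lesssim\sum_{c\notin\Pl}\big(T_ca+L\,T_c\sqrt D\big).
\]
At a deep node we can apply this inequality $d+1$ times. In each term we choose $\Pl$ through the velocities already used, of which there are at most $d$. We obtain
\[
a\le C\sum T_{c^0}\cdots T_{c^d}\,a+E_L,
\]
where the sum runs over the affinely independent tuples $(c^0,\dots,c^d)$ in $\V$. The function $E_L$ is $CL$ times a finite sum of products of the $T_c$ applied to $\sqrt D$. Each $T_c$ is a contraction in $L^2$, so $\iint E_L^2\lesssim L^2\e^4$.

The vectors $\hat c^0,\dots,\hat c^d$ are linearly independent. For small $\ell_0$, the $L^{d+1}$ nodes $z+\sum_ik_i\hat c^i$, $0\le k_i<L$, are therefore distinct. They occupy at most $(d+1)L$ time levels and lie in a ball of radius $C\e L$. The Cauchy--Schwarz inequality now bounds $T_{c^0}\cdots T_{c^d}a$ by the first term in \eqref{disp}.

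\textit{Step 3: the remaining fluid nodes.} Let $\mathsf n$ be the inner normal at a nearest boundary point. There is $\kappa>0$, depending only on $\V$, such that the velocities with $|c\cdot\mathsf n|<\kappa$ do not span $\R^d$. They lie in a hyperplane $\Pl$, and by \eqref{turn} it suffices to bound $a_c$ when $|c\cdot\mathsf n|\ge\kappa$.

In a ball of fixed radius, $\partial\Omega$ is a graph over $\mathsf n^\perp$ with slope at most $\kappa/(2\sqrt d)$. A step with velocity $c$ changes the height above this graph by at least $\kappa\e/2$, with the sign of $c\cdot\mathsf n$. So the population either moves away from the wall, or is reversed within $O(L)$ steps and then moves away. For a large constant $C_0\in\mathbb N$ and small $\ell_0$, it is at a deep node after exactly $C_0L$ steps. Apply \eqref{fly} along this path and Step 2 at its end. This proves \eqref{disp} with a new error term. That term is a sum of $O(L)$ copies of $C\sqrt D$ and $O(1)$ copies of $E_L$, composed with iterates of the streaming. Since streaming is a permutation, its $L^2$ norm is again $O(L\e^2)$.
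\end{proof}

\begin{corollary}\label{cor:equi}
On $(0,T)\times\T^d$, for every $T$, the families $|\gamma|^2$ and $|U|^2$ are equi-integrable, $\gamma^\perp\to0$ and $U-\av{c\gamma}\to0$ in $L^2$, and
\begin{equation}\label{stress}
\Pi-U\otimes U+\tau\av{AQ}\to0\quad\text{in }L^1 .
\end{equation}
\end{corollary}

\begin{proof}
For $0<\ell<\ell_0$ take $L=\lfloor\ell/\e\rfloor$. Then $a/\e$ is at most $C\ell^{-d/2}$ plus a function of $L^2$ norm $O(\ell)$. Hence $a^2/\e^2$ is equi-integrable. As $a\le1$ and $a\to0$ in measure, $\int_0^T\!\int a^3=o(\e^2)$. With \eqref{pointwise} this proves the first claims. It also shows that the set $S=\{a>\eta_0,\ t<T\}$ has measure $o(\e^2)$. For large $k$ the entropy bound gives
\[
\iint_S(1+|F|)\le(1+k)|S|+\frac{C\e^2}{\log k}.
\]
So this integral is $o(\e^2)$, and \eqref{stress} follows from \eqref{constit}.
\end{proof}

For $\eta>0$ let $y_\eta$ be a standard mollification of $y$ in $x$ at scale $\eta$. Let $\bar y$ be a further mollification of $y_\eta$ in $t$ at scale $\e\eta$.

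\begin{lemma}[Oscillations]\label{lem:osc}
For every compact $K\subset(0,\infty)\times\Omega$ and all small $\eta$,
\[
\limsup_{\e\to0}\Big\|\gamma-\sum_{j=0}^d\sigma_j\,\overline{\sigma_j\gamma}\Big\|_{L^2(K)}\le C_K\sqrt\eta .
\]
\end{lemma}

\begin{proof}
All norms in this proof are in $L^2_{t,x}$. Let $\Gamma=\chi\gamma$, where $\chi\in C_c^\infty((0,\infty)\times\Omega)$ equals $1$ near $K$ and is sampled at the nodes. By \eqref{apriori} and Corollary \ref{cor:equi},
\[
\|\Gamma_c(\cdot+\hat c)-\Gamma_c\|\lesssim\e,\qquad\|\Gamma^\perp\|\to0 .
\]
Take the discrete Fourier transform in space and time, with frequency $\xi\in(\R/2\pi\Z)^{1+d}$. Let $Z=\{0\}\cup\{(\pi,\pi e_j):1\le j\le d\}$, the set of frequencies of the $\sigma_j$, and let $\lambda_c=|e^{i\xi\cdot\hat c}-1|$.

The function $v\mapsto|e^{i\xi\cdot v}-1|$ is subadditive, and $\Lambda_j$ is generated by $(1,e_j)$, $(2,0)$ and the $(0,e_k)$ with $k\ne j$. By Lemma \ref{lem:geom} there is thus $\kappa>0$ such that $\max_{c\notin\Pl}\lambda_c\ge\kappa\dist(\xi,Z)$ for every hyperplane $\Pl$. In other words, the set $\{c:\lambda_c\ge\kappa\dist(\xi,Z)\}$ lies in no hyperplane. An affine function is controlled by its values on such a set, so
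\[
|\hat\Gamma(\xi)|\lesssim|\hat\Gamma^\perp(\xi)|+\dist(\xi,Z)^{-1}\max_c\lambda_c|\hat\Gamma_c(\xi)| .
\]
Given $N\ge1$, cut off $\hat\Gamma$ at distance $N\e$ from $Z$. Then $\Gamma=\sum_{j=0}^d\sigma_j\Gamma_j+\Gamma'$, where $\limsup\|\Gamma'\|\lesssim1/N$ and each $\Gamma_j$ has frequencies $|\xi|\le N\e$.

A shift by one node changes $\Gamma_j$ by $O(N\e)$. Hence $\|\bar\Gamma_j-\Gamma_j\|\lesssim N(\eta+\e)$. For $j\ne k$, the sign $\sigma_j\sigma_k$ alternates in some spatial direction, and a summation by parts gives $\|\overline{\sigma_j\sigma_k\Gamma_k}\|\lesssim(N+\eta^{-1})\e$. The quantity in the lemma is therefore $\lesssim N^{-1}+N\eta$. Choose $N=\eta^{-1/2}$.
\end{proof}

\section{Convergence}\label{sec:conv}

\subsection{Data of Bounded Entropy}
We begin with the general limit theorem.

\begin{theorem}[Limit System]\label{thm:limit}
Let $F$ be generated by \eqref{scheme} and \eqref{elbm}, and assume \eqref{standing}. Suppose that $U(0)\wto u_0$ and $(\sigma_jU_j)(0)\wto s_j^0$ in $L^2$. Then, along a subsequence, $U\wto u$ and $\sigma_jU_j\wto s_j$ weakly-$*$ in $L^\infty(0,\infty;L^2)$, and $(u,s)$ is a weak solution of \eqref{stag} with data $(\mathbb Pu_0,s^0)$.
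\end{theorem}

\begin{proof}
We identify the viscous terms, then the structure of $U$, and finally the convective terms.

\textit{Step 1: viscous terms and the wall.} Extract a subsequence along which $\sigma_j\gamma$, $\sigma_jq$ and $\sigma_jU\otimes U$ converge weakly for $0\le j\le d$. The last family converges in $L^1$ on bounded time intervals, by equi-integrability. All limits vanish almost everywhere outside $\Omega$. Let $q^j\in L^2$ be the limit of $\sigma_jq$, which is also that of $\sigma_jQ$.

The limits of $\sigma_j\gamma$ are affine in $c$ and coincide with those of $\sigma_jg$. For $j=0$ the odd part of the limit is $3c\cdot u$. For $j\ge1$ the limit vanishes on $\{c_j=0\}$ by Theorem \ref{thm:cons}(b), so it equals $3c_js_j$. Passing to the limit in Theorem \ref{thm:cons}(a), we find
\begin{equation}\label{grad}
3(c\otimes c):\nabla u=\tfrac12(q^0_c+q^0_{-c})\ \text{ in }\T^d,\qquad3c_j\,c\cdot\nabla s_j=q^j_c\ \text{ in }\Omega\text{ if }c_j\ne0 .
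\end{equation}
Since $\av Q=0$, the first identity gives $\Div u=0$. By \eqref{moments} and Plancherel's theorem it also gives
\begin{equation}\label{korn}
\|\nabla u\|\le\|q^0\|\qquad\text{for a.e. }t .
\end{equation}
Thus $u(t)\in H^1(\T^d)$ vanishes outside $\Omega$, which means $u(t)\in H^1_0(\Omega)$. The second identity shows that $\nabla s_j\in L^2((0,\infty)\times\Omega)$. Finally, $\av{A_{jk}Q}=\av{c_jc_kQ}$ involves only velocities with $c_j\ne0$. Hence, in $\Omega$,
\begin{equation}\label{visclim}
\tau\av{AQ}\wto\nu(\nabla u+\nabla u^T),\qquad\tau\sigma_j\av{A_{jk}Q}\wto\nu(1+2\delta_{jk})\partial_ks_j .
\end{equation}

\textit{Step 2: structure of $U$.} Fix a compact $K\subset(0,\infty)\times\Omega$ and a small $\eta$. Test Theorem \ref{thm:cons}, \eqref{mom} and \eqref{smom} with translates of the mollifier. Its derivatives with respect to $(\e\partial_t,\nabla)$ are $O(\e^{-1/2})$ in $L^2_tL^\infty_x$. Uniformly near $K$, and together with all $x$-derivatives, we obtain
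\begin{gather}
\e\partial_t\bar r+\Div\bar m=O(\e^{3/2}),\qquad\e\partial_t\bar m+\tfrac13\nabla\bar r=-\e\Div\bar\Pi+O(\e^{3/2}),\label{acoustic}\\
\partial_t\overline{\sigma_jm_j}=-\sum_k(1+\tfrac12\delta_{jk})\partial_k\overline{\sigma_j\Pi_{jk}}+O(\e^{1/2}),\qquad\overline{\sigma_jg_c}=O(\e^{3/2})\ \text{ if }c_j=0 .\label{slow}
\end{gather}
By Lemma \ref{lem:bounds}, for every $l$ the functions $\bar r$, $\bar m$, $\overline{\sigma_jm_j}$ are bounded in $L^\infty_tC^l_x$, and $\bar\Pi$, $\overline{\sigma_j\Pi}$ are bounded in $L^2_tC^l_x$. Put $W(y)=\nabla y-\nabla y^T$. The time derivatives of $W(\bar m)$ and $\overline{\sigma_jm_j}$ are then bounded in $L^2_tC^l_x$. By the Arzel\`a--Ascoli theorem,
\[
W(\bar m)\to W(u_\eta),\qquad\overline{\sigma_jm_j}\to s_{j,\eta}\qquad\text{uniformly on }K,
\]
while $\bar m\wto u_\eta$. For $j\ge1$, the function $\overline{\sigma_j\gamma}$ is affine in $c$ and vanishes on $\{c_j=0\}$, up to errors that tend to zero in $L^2(K)$. It therefore converges to $3c_js_{j,\eta}$ in $L^2(K)$. Lemma \ref{lem:osc} and Corollary \ref{cor:equi} now yield
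\begin{equation}\label{twoscale}
\limsup_{\e\to0}\Big\|U-\bar m-\sum_{j=1}^d\sigma_js_{j,\eta}e_j\Big\|_{L^2(K)}\le C_K\sqrt\eta .
\end{equation}

\textit{Step 3: convective terms.} As in \cite{LM}, the equations \eqref{acoustic} imply that, in $L^2(K)$,
\[
\Div(\bar m\otimes\bar m)=W(\bar m)\bar m+\nabla\big(\tfrac12|\bar m|^2-\tfrac16\bar r^2\big)-\e\partial_t(\bar r\bar m)+o(1).
\]
So $\iint\bar m\otimes\bar m:\nabla\psi\to\iint u_\eta\otimes u_\eta:\nabla\psi$ for solenoidal $\psi$ supported in $K$.

Insert \eqref{twoscale} into $U\otimes U$ and $\sigma_jU_jU_k$, and expand. A term that carries a non-constant sign $\sigma_j$ or $\sigma_j\sigma_k$ tends weakly to zero, because its other factors are bounded in $L^\infty_tC^1_x$. Letting $\e\to0$ and then $\eta\to0$, we get
\[
\iint U\otimes U:\nabla\psi\to\iint\Big(u\otimes u+\sum_js_j^2e_j\otimes e_j\Big):\nabla\psi,\qquad\sigma_jU_jU_k\wto(1+\delta_{jk})s_ju_k .
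\]
By equi-integrability, the first limit persists when $\psi(0)\ne0$, and the second holds in $L^1((0,T)\times\T^d)$, that is, up to the wall.

We combine these limits with \eqref{stress} and \eqref{visclim}. Then \eqref{mom}, tested with solenoidal fields, becomes \eqref{stag-u}. The $k$-th flux component in \eqref{smom} converges to
\[
(1+\tfrac12\delta_{jk})\big[(1+\delta_{jk})s_ju_k-\nu(1+2\delta_{jk})\partial_ks_j\big]=(s_jb_j-K_j\nabla s_j)_k ,
\]
which proves \eqref{stag-weak}.
\end{proof}

\begin{remark}
The amplitudes $s_j$ cannot be omitted. Take $\Omega=\T^2$ and $F^0=M(1,\e\sigma_1\phi\,e_1)$, with $\phi$ smooth and $\partial_1\partial_2(\phi^2)\not\equiv0$. If $u$ solved \eqref{ns}, it would vanish by Theorem \ref{thm:2d}. Then $s_2=0$, $s_1$ would solve a heat equation with datum $\phi$, and $\partial_1(s_1^2)e_1$ would be a gradient. This is false for small $t$.
\end{remark}

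\subsection{Convergence to Leray Solutions}

\begin{definition}[Well-Prepared Initial Data]
The data are well-prepared for $u_0\in L^2_\sigma$ if $F^0>0$ and $(F^0-1)/\e\to3c\cdot u_0$ in $L^2$.
\end{definition}

Such data exist for every $u_0$. One may take the equilibrium with $\rho=1$ and $J=\e u_0^\e$, where $u_0^\e$ is the cell average of $u_0$, truncated at height $\e^{-1/2}$. Since $H(F)\le|F-1|^2$ and $H(F)\sim\frac12|F-1|^2$ as $F\to1$, well-prepared data satisfy
\begin{equation}\label{init}
\frac1{3\e^2}\int H(F^0)\to\frac12\|u_0\|^2 .
\end{equation}
The following is our first main result.

\begin{theorem}[Convergence to Leray Solutions]\label{thm:leray}
Let $h=\e$ and $\omega\in(0,2)$. Let $F$ be generated by \eqref{scheme} and \eqref{elbm} from data that are well-prepared for $u_0\in L^2_\sigma$. Then every sequence $\e\to0$ has a subsequence along which, for all $T>0$,
\[
U\wto u\ \text{ weakly-$*$ in }L^\infty(0,\infty;L^2),\qquad\mathbb PU\to u\ \text{ in }L^2(0,T;L^2),
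\]
where $u$ is a Leray solution of \eqref{ns} with datum $u_0$ and viscosity $\nu=\frac13(\frac1\omega-\frac12)$. If \eqref{energy} is an equality on $[0,T]$, then $\sup_{t\le T}\|U(t)-u(t)\|\to0$. For $d=2$ this holds for every $T$ and for the whole sequence.
\end{theorem}

\begin{proof}
Theorem \ref{thm:limit} applies with $s^0=0$.

\textit{Step 1: the amplitudes vanish.} We use the classical $L^1$ contraction argument and omit the index $j$. For almost every $t$ we have $b\in H^1_0(\Omega)$ and $s\in H^1(\Omega)$. Hence $sb$ and $|s|b$ belong to $W^{1,1}_0(\Omega)$, and $G=-\Div(sb)$ lies in $L^1((0,T)\times\Omega)$. Extend $s$ and $G$ by zero to $t<0$, and denote mollification in time by a tilde. By \eqref{stag-weak} and density,
\[
\int_\Omega\psi\,\partial_t\tilde s+K\nabla\tilde s\cdot\nabla\psi=\int_\Omega\tilde G\psi\qquad\text{for all }\psi\in H^1(\Omega)\cap L^\infty .
\]
Choose $\psi=\beta'(\tilde s)$ with $\beta(y)=\sqrt{y^2+\theta^2}-\theta$, and drop the non-negative diffusion term. Integrate in time, remove the mollification and let $\theta\to0$. For almost every $t$,
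\[
\int_\Omega|s(t)|\le\int_0^t\!\!\int_\Omega G\operatorname{sign}s=-\int_0^t\!\!\int_\Omega\Div(|s|b)=0 .
\]
So $s=0$, and $u$ is a weak solution of \eqref{ns}.

\textit{Step 2: a relative energy inequality.} Let $t_\e\to t$ be grid times. Identity \eqref{mom} also holds with $t_\e$ as the initial time. Its limit shows that
\begin{equation}\label{weakt}
\mathbb PU(t_\e)\wto u(t)\quad\text{in }L^2 .
\end{equation}
Let $0<\theta<\eta_0$. On $\{a\le\theta\}$, Theorem \ref{thm:stab}(ii) gives $F^*-M_F=(1-\omega)f+O(\theta|f|)$ and $\e^2q=-\omega f+O(\theta|f|)$. Since $\frac12(1-(1-\omega)^2)=\tau\omega^2$,
\begin{equation}\label{sharp}
H(F)-H(F^*)=\tau\e^4|q|^2+O(\theta D)\qquad\text{on }\{a\le\theta\}.
\end{equation}
Elsewhere the left-hand side is non-negative. As $q1_{\{a\le\theta\}}\wto q^0$, lower semicontinuity and \eqref{korn} yield
\[
\liminf_{\e\to0}\frac1{3\e^4}\int_0^{t_\e}\!\!\int\big(H(F)-H(F^*)\big)\ge\nu\int_0^t\|\nabla u\|^2-C\theta .
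\]
At time $t_\e$ put $\gamma'=\gamma1_{\{a\le\theta\}}$. With $\kappa>0$ independent of $\theta$,
\[
\e^{-2}\int H(F)\ge(\tfrac12-C\theta)\|\gamma'\|^2+\kappa\|\gamma-\gamma'\|^2 .
\]
The difference $U-\av{c\gamma'}$ is bounded in $L^2$ and is $O(\e/\theta)$ in $L^1$. Hence \eqref{weakt} gives
\[
\|\gamma'\|^2=3\|u(t)\|^2+\|\gamma'-3c\cdot u(t)\|^2+o(1).
\]
Insert these bounds and \eqref{init} into \eqref{balance}, and let $\theta\to0$. For some $\kappa'>0$ we obtain
\begin{equation}\label{relen}
\kappa'\limsup_{\e\to0}\|\gamma(t_\e)-3c\cdot u(t)\|^2\le\tfrac12\|u_0\|^2-\tfrac12\|u(t)\|^2-\nu\int_0^t\|\nabla u\|^2 .
\end{equation}
In particular, $u$ is a Leray solution.

\textit{Step 3: strong convergence.} By \eqref{twoscale} with $s=0$ and equi-integrability, $U$ is approximated in $L^2(0,T;L^2)$, to any accuracy as $\e\to0$, by $\chi\bar m$ with a suitable cut-off $\chi$ and scale $\eta$. The functions $\chi\bar m(t)$ lie in a fixed compact subset of $L^2$. By \eqref{weakt}, $\mathbb PU-u$ tends to zero weakly, uniformly in $t\le T$. Therefore
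\[
\int_0^T\|\mathbb PU-u\|^2=\int_0^T\!\!\int(\mathbb PU-u)\cdot(U-u)\to0 .
\]
If the energy equality holds, then $u\in C([0,T];L^2)$, and \eqref{relen} shows that $\gamma(t_\e)\to3c\cdot u(t)$ in $L^2$ whenever $t_\e\to t\le T$. By \eqref{pointwise}, $|U-\av{c\gamma}|\lesssim a|\gamma|$, where $a\le1$ tends to zero in measure. So $U(t_\e)\to u(t)$ in $L^2$, which is the uniform convergence claimed. The last assertion follows from Theorem \ref{thm:2d}.
\end{proof}

\subsection{The Classical Scheme in Two Dimensions}\label{sec:poly}
The collision \eqref{lbgk} can create entropy, but only at sixth order in $a$. In two dimensions the dispersion estimate absorbs this error.

\begin{theorem}[Polynomial Equilibrium]\label{thm:poly}
Consider the D2Q9 scheme \eqref{scheme}, \eqref{lbgk} with $h=\e$, $\omega\in(0,2)$ and data that are well-prepared for $u_0\in L^2_\sigma$. Let $u$ be the Leray solution and let $T>0$. For all small $\e$ the populations stay positive on $[0,T]$, and $\sup_{t\le T}\|U(t)-u(t)\|\to0$.
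\end{theorem}

\begin{proof}
We analyse a hybrid scheme and then show that it coincides with the classical one. Let $\delta\in(0,\eta_0)$ be small. No constant below depends on $\delta$.

\textit{Step 1: the hybrid scheme.} Use $\Col_{pol}$ on $\mathcal G=\{a\le\delta,\ t<T_\e\}$ and $\Col$ elsewhere. Here $T_\e$ is the first grid time $t$ at which $t\ge T$ or
\[
Y_\e(t):=\e^{-4}\int_0^t\!\!\int_{\{a\le\delta\}}a^6\ \ge1 .
\]
On $\mathcal G$, \eqref{expand} gives $F^*-M_F=(1-\omega)f+O(a^3)$. Hence $F^*>0$ there and, with some $\kappa>0$,
\[
H(F)-H(F^*)\ge\kappa D-Ca^6 .
\]
It follows that $\int H(F)\lesssim\e^2$ before $T_\e$. The last step raises $Y_\e$ by $O(\delta^4)$, so $Y_\e(T_\e)\le2$. Thus \eqref{apriori} holds with $D+a^61_{\mathcal G}$ in place of $D$, and \eqref{constit} is unchanged.

Besides positivity and conservation, these are the only properties of the collision used from Lemma \ref{lem:bounds} up to \eqref{weakt}. So the hybrid scheme converges weakly to $u$, and Lemma \ref{lem:disp} gives $a\le C/L+E_L$. The choice $L=\lceil2C/\lambda\rceil$ and Chebyshev's inequality show that
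\begin{equation}\label{weak4}
|\{a>\lambda,\ t<T_\e\}|\lesssim\e^4\lambda^{-4},\qquad0<\lambda\le1 .
\end{equation}
For $\lambda\lesssim\e$, where this $L$ is not admissible, the bound is trivial. Integration in $\lambda$ gives
\begin{equation}\label{six}
\e^{-4}\iint_{\{a\le\theta,\ t<T_\e\}}a^6\lesssim\theta^2,\qquad0<\theta\le\delta .
\end{equation}
For small $\delta$ we conclude that $Y_\e(T_\e)<1$, and hence $T_\e\ge T$.

\textit{Step 2: the entropy error vanishes.} Let $Y=\limsup Y_\e(T_\e)$ and $\theta<\delta$. On $\mathcal G\cap\{a\le\theta\}$, identity \eqref{sharp} acquires the error $O(a^3\sqrt D+a^6)$. Its integral is $O(\theta\e^4)$ by \eqref{six}. On the rest of $\mathcal G$ we use $H(F)-H(F^*)\ge-Ca^6$. So \eqref{relen} holds with $CY$ added on the right. By the energy equality,
\[
\limsup_{\e\to0}\sup_{t\le T+2}\|\gamma(t)-3c\cdot u(t)\|^2\lesssim Y .
\]
The set $u([0,T+2])$ is compact in $L^2$. For fixed $L$ and balls $B$ of radius $C\e L$, we thus have $\|a(t)\|_{L^2(B)}\le\e(C\sqrt Y+o(1))$, uniformly in $B$ and $t\le T+2$. A cell has area $\e^2$. With Lemma \ref{lem:disp} we obtain, for $t<T_\e$,
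\begin{equation}\label{sup}
a\le C_1\sqrt Y+o(1),\qquad a\le C_1\sqrt Y/L+o(1)+E_L .
\end{equation}
Fix $\lambda>0$. If $\lambda>C_1\sqrt Y$, the set in \eqref{weak4} is eventually empty. Otherwise take $L=\lceil2C_1\sqrt Y/\lambda\rceil$. In both cases
\[
\limsup_{\e\to0}\e^{-4}|\{a>\lambda,\ t<T_\e\}|\lesssim Y\lambda^{-4} .
\]
Multiply by $6\lambda^5$ and integrate over $(0,\delta)$. The reverse Fatou lemma applies by \eqref{weak4}, and it gives $Y\le C\delta^2Y$. So $Y=0$ for small $\delta$. By \eqref{sup}, $a\to0$ uniformly on $[0,T_\e)$. For small $\e$ the hybrid scheme therefore uses only $\Col_{pol}$ before time $T$. The convergence of $U$ follows from that of $\gamma$ as before.
\end{proof}

\section{Error Estimates}\label{sec:err}

We now take $\Omega=\T^d$ and allow any mesh size $h\le\e$, with $\nu$ given by \eqref{visc}. Let $\|y\|_h^2=h^d\sum_x|y(x)|^2$. For a smooth solution $(u,p)$ of \eqref{ns} with $\int p=0$, the consistent initial populations are, cf.\ \cite{Sko},
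\[
F^0_{con}=M\big(1+3\e^2p(0),\e u(0)\big)-\frac{3\e h}\omega(c\otimes c):\nabla u(0).
\]

\begin{theorem}[Uniform Error Estimates]\label{thm:error}
Let $0<\omega_0\le\omega\le2$ and $h\le\e\le\e_0$. Let $(u,p)$ be a smooth solution of \eqref{ns} on $[0,T]\times\T^d$ with $\int p=0$. For every $F^0\ge0$, the solution of \eqref{scheme} and \eqref{elbm} satisfies
\[
\max_{t^n\le T}\|U(t^n)-u(t^n)\|_h\le C\big(\e^2+\e^{-1}\|F^0-F^0_{con}\|_h\big).
\]
The constants $C$ and $\e_0$ depend only on $T$, $\omega_0$ and a bound for $(u,p)$ in $C^k([0,T]\times\T^d)$, where $k$ is a fixed integer.
\end{theorem}

\begin{proof}
We build a comparison state $R$ from $(u,p)$ and then apply Gronwall's lemma to the relative entropy. Let $(\mathcal SR)_c(t,x)=R_c(t+\Delta t,x+hc)$. Its Taylor expansion is that of $e^{h\X}R$.

\textit{Step 1: the comparison state.} Let $\mathsf M=M(1+3\e^2p,\e u+\e^3v)$, with a smooth field $v$ to be chosen. By \eqref{expand},
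\[
\mathsf M=1+\e M_1+\e^2M_2+\e^3M_3+O(\e^4),\qquad M_1=3c\cdot u,\quad M_2=3p+\tfrac92A:u\otimes u .
\]
Here $\av{cM_3}=v$, and $M_3$ is odd in $c$ because $\mathsf M$ is invariant under $(\e,c)\mapsto(-\e,-c)$. Let $\Phi(z)=z-\tau z^2+\tau'z^3$ be the cubic Taylor polynomial of $\omega(e^z-1)/(e^z-1+\omega)$, and put
\[
R_0=\mathsf M-\omega^{-1}\Phi(h\X)\mathsf M .
\]
We have $(e^z-1+\omega)(1-\Phi(z)/\omega)=\omega+O(z^4)$, and the derivatives of $\mathsf M$ are $O(\e)$. Hence
\begin{equation}\label{res0}
\mathcal SR_0-R_0+\omega(R_0-\mathsf M)=O(h^4\e)=O(h\e^4).
\end{equation}
Let $\lambda=h/\e\le1$ and $\partial_c=c\cdot\nabla$. Then $h^{-1}\Phi(h\X)\mathsf M=\e Z_1+\e^2Z_2+\e^3Z_3+O(\e^4)$, where
\begin{gather*}
Z_1=\partial_cM_1,\qquad Z_2=\partial_tM_1+\partial_cM_2-\tau\lambda\partial_c^2M_1,\\
Z_3=\partial_cM_3+\partial_tM_2-\tau\lambda(2\partial_c\partial_tM_1+\partial_c^2M_2)+\tau'\lambda^2\partial_c^3M_1 .
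\end{gather*}
The functions $Z_1$ and $Z_3$ are even in $c$, and $Z_2$ is odd. By \eqref{moments} and $\nu=\tau\lambda/3$, their remaining conserved moments are
\[
\av{Z_1}=\Div u=0,\qquad\av{cZ_2}=\partial_tu+\Div(u\otimes u)+\nabla p-\nu\Delta u=0,\qquad\av{Z_3}=\Div v+S .
\]
The function $S$ does not depend on $v$. It is $3\partial_tp$ plus spatial derivatives, so it has mean zero. We choose $v=-\nabla\Delta^{-1}S$. The mass and momentum of $R_0-\mathsf M$ are then $O(h\e^4)$. Consequently, in $C^1([0,T]\times\T^d)$,
\[
M_{R_0}-\mathsf M=O(h\e^4),\qquad R_0-M_{R_0}=O(\Delta t).
\]

It remains to account for the limiter $\alpha$. By Theorem \ref{thm:stab}(ii), $\N_0=\N(R_0)$ is $O(\Delta t^2)$ in the Lipschitz norm. Put $R=R_0+\omega^{-1}\N_0$. Then $M_R=M_{R_0}$ and
\[
\mathcal SR-\Col R=\big[\mathcal SR_0-R_0+\omega(R_0-M_{R_0})\big]+\omega^{-1}(\mathcal S-1)\N_0+\big[\N_0-\N(R)\big].
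\]
By \eqref{res0} and Theorem \ref{thm:stab}(ii), the three terms are $O(h\e^4)$, $O(h\Delta t^2)$ and $O(\Delta t^3)$. Thus
\begin{equation}\label{res}
|\mathcal SR-\Col R|\lesssim\Delta t\,\e^3,\qquad|R-M_R|\lesssim\Delta t,\qquad|R(0)-F^0_{con}|\lesssim\e^3 .
\end{equation}

\textit{Step 2: the relative entropy inequality.} Let $\mathcal E^n=h^d\sum_xH(F|R)(t^n,x)$. Streaming permutes the populations, so $\mathcal E^{n+1}=h^d\sum_xH(\Col F|\mathcal SR)(t^n,x)$. For $R',R''$ near $1$ and any $G\ge0$,
\begin{gather*}
H(G|R'')=H(G|R')+\av{(G-R')\log(R'/R'')}+H(R'|R''),\\
|G-R'|\lesssim H(G|R')^{1/2}+H(G|R').
\end{gather*}
Take $G=\Col F$, $R'=\Col R$ and $R''=\mathcal SR$. By \eqref{res}, Young's inequality and Theorem \ref{thm:stab}(iii),
\[
\mathcal E^{n+1}\le(1+C\Delta t)\,\mathcal E^n+C\Delta t\,\e^6 .
\]
Gronwall's lemma gives $\mathcal E^n\lesssim\mathcal E^0+\e^6\lesssim\|F^0-F^0_{con}\|_h^2+\e^6$. The velocity $U_R$ of $R$ is $u+O(\e^2)$. The map $F\mapsto J/\rho$ is bounded, and it is Lipschitz near $1$. So $\e^2|U-U_R|^2\lesssim H(F|R)$, and the theorem follows.
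\end{proof}

\begin{corollary}
With $F^0=F^0_{con}$ the error is $O(\e^2)$, which is $O(h^2)$ in the diffusive scaling. With the equilibrium data $F^0=M(1,\e u(0))$ it is $O(\e)$. For $\omega=2$ the scheme converges at these rates to any smooth solution of the incompressible Euler equations.
\end{corollary}

\section{Conclusion}\label{sec:conc}

The entropy inequality of the entropic lattice Boltzmann method is enough to prove its convergence to Leray solutions. Free flights prevent concentration, and the conservative form of the staggered equations prevents the creation of grid-scale oscillations. The same entropy gives error estimates that are uniform in the Reynolds number.

In three dimensions the convergence is along subsequences, and it is strong only for the solenoidal part unless the limit satisfies the energy equality. We do not treat the polynomial scheme for rough three-dimensional flows, the lattice D3Q15, for which Lemma \ref{lem:geom} fails, or convergence rates in the presence of walls.

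\appendix

\section{Proof of Theorem \ref{thm:stab}}\label{app:stab}

\subsection{Entropy Inequality}
Conservation is clear. The vector $\Col F$ is a convex combination of $F$ and $F+\alpha(M_F-F)\ge0$, in which $F$ has weight $1-\beta$, where $\beta=\omega/2$. This gives the claims on positivity. The function $\phi(y)=H(F+y(M_F-F))-H(M_F)$ is convex, with $\phi(0)=D$, $\phi(1)=0$ and $\phi(\alpha)\le D$. Hence
\[
\phi(\alpha\beta)\le(1-\alpha\beta)D\le(1-\beta)D\ \text{ if }\alpha\beta\le1,\qquad\phi(\alpha\beta)\le\frac{\alpha\beta-1}{\alpha-1}D\le\beta D\ \text{ if }\alpha\beta>1 .
\]
If $\alpha\equiv2$ and $\omega\le1$, then $\Col F$ is a convex combination of $F$ and $M_F$, the first bound applies, and $\N=0$.

\subsection{Expansion near Equilibrium}
The pair $(\mu,f)$ is a smooth coordinate system near $F=1$, where $f$ ranges over the orthogonal complement of the affine functions. Write $f=\varrho\vartheta$ with $\varrho=|f|$. Since $\log M(\mu)$ is affine,
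\[
H(M(\mu)+y\vartheta)-H(M(\mu))=y^2k(\mu,\vartheta,y)
\]
for small $y$, with $k$ smooth and positive. By strict convexity, $\alpha=1+\zeta$, where $\zeta>0$ solves $\zeta^2k(\mu,\vartheta,-\varrho\zeta)=k(\mu,\vartheta,\varrho)$. The implicit function theorem at $\zeta=1$, $\varrho=0$ gives $\alpha=2+\varrho\Psi(\mu,\vartheta,\varrho)$ with $\Psi$ smooth. So $\N=-\frac\omega2\varrho^2\Psi\vartheta$, and (ii) follows by differentiation.

\subsection{Relative Entropy}
Let $M=M_R$, $\theta=|R-M|$ and $y=F-R$. By (ii), $|\Col R-M|\le C\theta$. Since $\log M$ is affine, (i) gives
\begin{equation}\label{contract}
H(\Col G|M)\le H(G|M)\qquad\text{for all }G\ge0 .
\end{equation}
Suppose first that $y$ is small. Since $\Col\in C^{1,1}$ and $\Col M=M$,
\[
\big|\big(\Col(R+y)-\Col R\big)-\big(\Col(M+y)-M\big)\big|\le C\theta|y| .
\]
Also, $H(R+y|R)=\av{y^2k(R,y)}$ with a smooth positive $k$. Together with \eqref{contract}, these facts give
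\[
H(\Col F|\Col R)\le H(\Col(M+y)|M)+C\theta|y|^2\le H(M+y|M)+C\theta|y|^2\le H(F|R)+C'\theta|y|^2,
\]
and $|y|^2\lesssim H(F|R)$. If $y$ is not small, then $1+|F|+|\Col F|\lesssim H(F|R)$. Replacing $R$ and $\Col R$ by $M$ changes the two relative entropies by $O(\theta(1+|F|))$. Now \eqref{contract} with $G=F$ proves (iii). \qed

\section{Proof of Theorem \ref{thm:cons}}\label{app:cons}

Put $\varphi_c^\pm(t,x)=\varphi_c(t\pm\frac{\e^2}2,x\pm\frac{\e c}2)$. Suppose that streaming takes $(z,c)$ to $(z',c')$. We compare the integral of $\varphi_c^+$ over the space-time cell of $z$ with that of $\varphi_{c'}^-$ over the cell of $z'$. For a free flight they are equal. For a bounce-back they are equal if $\varphi$ is even and opposite if $\varphi$ is odd. Both vanish for a bounce-back if $\varphi$ is supported in $\R\times\Omega$ and $\e$ is small.

For $j\ge1$, the sign $\sigma_j$ is preserved by a free flight with $c_j\ne0$. It is reversed by a free flight with $c_j=0$ and by every bounce-back. Summing over all pairs $(z,c)$, we obtain
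\[
\iint\sigma_j\av{(F^*-1)\varphi^+}=\pm\int_{\e^2}^\infty\!\!\int\sigma_j\av{(F-1)\varphi^-},
\]
with the upper sign in case (a) and the lower sign in case (b). Substitute $F^*-1=\e g+\frac{\e^2}2Q$ and $F-1=\e g-\frac{\e^2}2Q$. This gives
\[
\iint\sigma_j\Big\langle\e g\,(\varphi^+\mp\varphi^-)+\frac{\e^2}2Q\,(\varphi^+\pm\varphi^-)\Big\rangle\pm\int_0^{\e^2}\!\!\int\sigma_j\av{(F^0-1)\varphi^-}=0 .
\]
By Taylor's formula, in $L^2_tL^\infty_x$,
\[
\varphi^+-\varphi^-=\e\X\varphi+O\big(\e^3\|\X^3\varphi\|_{L^2_tL^\infty_x}\big),\qquad\varphi^++\varphi^-=2\varphi+O\big(\e^2\|\X^2\varphi\|_{L^2_tL^\infty_x}\big).
\]
The functions $g$ and $Q$ are bounded in $L^2_tL^1_x$ by Lemma \ref{lem:bounds}. Moreover, $\|F^0-1\|_{L^1}\lesssim\e$, and $\varphi^-=\varphi(0)+O(\e)$ on $(0,\e^2)$. Dividing by $\e^2$ in case (a) and by $2\e$ in case (b) proves the theorem. \qed

\end{document}
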